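\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\C{\mathbb C}
\def\F{\mathbb F}\def\Af{\mathbb A_f}\def\O{\mathcal O}\def\cH{\mathcal H}
\def\fl{\mathfrak l}\def\fg{\mathfrak g}

\begin{document}
\title[Integral homology below the dimension of flats]
{The integral homology of congruence covers below the dimension of flats}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the homology of congruence covers of classical locally symmetric spaces, compact ones included, is stable with arbitrary coefficients in a linear range of degrees. For the standard lattices in $\SO(p,q)$ and $\SU(p,q)$ with $p>2q$, the range consists of all degrees below the dimension $q$ of the maximal flats, and this is optimal. In the stable range, the mod $\ell$ Betti numbers of the cover of level $N$ and the logarithm of the order of its torsion are bounded by a power of $\log N$.
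\end{abstract}
\maketitle

\section{Introduction}
Let $M$ be an arithmetic quotient of an irreducible symmetric space of rank $r$. Its compact maximal flats have dimension $r$. For subgroups of $\SL_m\Z$, Avramidi and Nguyen-Phan \cite{AN} showed that these flats span larger and larger subspaces of $H_r$ in congruence covers. Rationally, no cycles of smaller dimension can behave in this way, because below degree $r$ all rational cohomology comes from invariant forms \cite{BW,LS}. The proof of that fact is analytic and says nothing about torsion. So one wants to know whether homology also stays under control below the dimension of flats when the coefficients are integral or finite. If the lattice has many unipotent elements, then methods from algebraic $K$-theory apply. If $M$ is compact there are no unipotents, and little has been known beyond degree one.

We answer the question, in a linear range of degrees, for groups defined by forms. Let $G$ be the simply connected group of a quadratic or hermitian form of rank $n$ over a number field $k$. In Section \ref{forms} we attach to the form a positive index $p$ and a negative index $q$. We say that a degree $j$ is in the \emph{stable range} if
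\begin{equation}\label{range}
q\geq j+1,\qquad p\geq 2j+3,\qquad n\geq 3j+4 .
\end{equation}
For the standard lattices in simple Lie groups, cocompact or not, this reads as follows.
\begin{center}
\begin{tabular}{l|l}
Lie group & stable range\\ \hline
$\SO(p,q)$, $\SU(p,q)$, $\Sp(p,q)$ & $j<q$ and $2j+3\leq p$\\
$\SL_n\R$, $\SL_n\C$, $\SO_n\C$, $\Sp_{2n}\R$, $\Sp_{2n}\C$, $\SO^*(2n)$ & $3j+4\leq n$
\end{tabular}
\end{center}
For instance, the form $x_1^2+\dots+x_p^2-\sqrt2\,(y_1^2+\dots+y_q^2)$ gives compact quotients of the symmetric space of $\SO(p,q)$. If $p>2q$, every degree below the rank is in the stable range. Hermitian forms over real quadratic extensions give compact quotients of $\SL_n\R/\SO(n)$.

For an abelian group $A$, put
$$\widetilde H^j(G;A)=\varinjlim_{\Gamma}H^j(\Gamma;A),$$
where $\Gamma$ runs over the congruence subgroups of $G(k)$. The group $G(k)$ acts on this limit by conjugation.

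\begin{thm}\label{main}
If $j$ is in the stable range, then $G(k)$ acts trivially on $\widetilde H^j(G;A)$ for every abelian group $A$.
\end{thm}

In other words, a cohomology class and its translate by any element of $G(k)$ become equal in some congruence cover. For $j=1$ and $A=\Q/\Z$ this is the abelian part of the centrality of the congruence kernel, so the theorem is a congruence subgroup property in higher degrees. The proof has three steps.
\begin{itemize}
\item[1)] We build a complex of orthonormal frames congruent to a fixed frame $e_1,\dots,e_m$, and show by strong approximation that it is highly acyclic. Each degree of acyclicity uses up exactly one negative direction of the form. This is how the rank enters.
\item[2)] In the limit over congruence covers, the quotient of this complex is a single simplex. It follows inductively that a class is determined by its restrictions to the stabilizers of the vectors $e_i$.
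\item[3)] The reflection $r_i$ in $e_i$ centralizes the $i$-th stabilizer, so $\prod_i(r_i-1)$ kills cohomology. We show that only trivial representations satisfy this identity.
\end{itemize}

The theorem has strong consequences at finite level. Fix a $\Q$-embedding of $\mathrm{Res}_{k/\Q}G$ in some $\GL_R$. Let $\Gamma=G(k)\cap\GL_R\Z$, let $\Gamma(N)$ be its principal congruence subgroups, and let $\omega(N)$ be the number of primes dividing $N$.

\begin{thm}\label{growth}
Let $j$ be in the stable range. There is a constant $C$ such that the following hold for all $N\geq2$.
\begin{enumerate}
\item $\Gamma$ acts trivially on $H_j(\Gamma(N);\Z[1/N])$, and this group depends only on the set of primes dividing $N$.
\item $\dim H_j(\Gamma(N);F)\leq C\,\omega(N)^C$ for every field $F$.
\item $\log|H_j(\Gamma(N);\Z)_{\rm tors}|\leq C\,\omega(N)^C\log N$.
\end{enumerate}
\end{thm}

So in the towers $\Gamma(\ell^t)$, where flats give unbounded homology in \cite{AN}, the Betti numbers in the stable range are bounded over every field and the torsion is polynomial in the volume. The conjecture of Bergeron and Venkatesh \cite{BV} predicts only that this torsion is subexponential in the volume.

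\begin{rem}
The condition $j<q$ is optimal. For $A=\Q$, Theorem \ref{main} implies that $H^j(\Gamma;\Q)$ is the same for all congruence subgroups. In degree $q$, the Betti numbers of the standard cocompact lattices in $\SO(p,q)$ and $\SU(p,q)$ are unbounded (see \cite{MR} and \cite[Ch.~VIII]{BW}). We do not claim that the other two inequalities in (\ref{range}) are optimal. The theorems say nothing about units of division algebras, for which $n=1$.
\end{rem}

\subsection*{Related work}
Flat cycles in other spaces, and lower bounds for their span, are studied in \cite{Ts,ST}. For $\SL_n\Z$, stability of congruence subgroups was proved by Charney \cite{Ch} away from the level, and in a representation-theoretic form by Putman \cite{Pu}. Calegari and Emerton \cite{CE} proved that the completed homology of $\SL_n\Z$ is stable and carries a trivial action. Their theorem is the model for Theorem \ref{main}. These arguments use elementary matrices.

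Ab\'ert, Bergeron, Fr\k aczyk and Gaboriau \cite{ABFG} showed that mod $\ell$ Betti numbers and the logarithm of torsion are $o(\mathrm{vol})$ in degrees below the $\Q$-rank, a range that is empty for compact quotients. For cocompact higher rank lattices, Slutsky \cite{Sl} recently obtained a general $o(\mathrm{vol})$ bound for the logarithm of the torsion in degree one. Degree one of Theorem \ref{main} also follows from the congruence subgroup property where that is known, beginning with Kneser's work on spin groups \cite{Kn}. To our knowledge, Theorems \ref{main} and \ref{growth} are new for cocompact lattices in all degrees $j\geq2$.

The closest method is that of Collinet \cite{Co}, who used frames and strong approximation to prove homological stability for the full unitary groups over rings of $S$-integers. Our complex is an orthogonal version of the congruence complexes of \cite{Ch,Pu}. Its acyclicity is proved by a bad simplex argument of the kind described in \cite{HV}, and the spectral sequence argument goes back to Quillen.

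\section{Hermitian modules}\label{forms}
\subsection*{Classical groups}
Let $D$ be a finite dimensional $k$-algebra with a $k$-linear involution $*$. We assume that either $D$ is central simple over $k$, or $D$ is an Azumaya algebra over a quadratic \'etale $k$-algebra on which $*$ is nontrivial. Put $\delta=\dim_kD$. A \emph{hermitian module} is a free right $D$-module $V$ of finite rank $n(V)$ with a nondegenerate hermitian form $h$. Let $U(V)$ be its unitary group, and let $G(V)$ be the simply connected cover of the derived group of $U(V)^\circ$. Every simply connected absolutely almost simple group of classical type, other than a triality form, arises in this way \cite[\S26]{KMRT}. The reader may keep in mind the case $D=k$ and $G(V)=\Spin(V)$.

\subsection*{The indices $p$ and $q$}
Call a real place $v$ \emph{signed} if $D_v\cong M_f(F)$, where $F$ is $\R$, $\C$ or $\mathbb H$, and $*$ is adjoint to a hermitian form on $F^f$ for the usual conjugation. We assume that these forms on $F^f$ are definite. This can always be arranged without changing $U(V)$, by replacing $h$ with $c^{-1}h$ and $x^*$ with $c^{-1}x^*c$ for a suitable $c=c^*$ in $D^\times$.

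At a signed place, $V_v$ corresponds to a hermitian space over $F$ of dimension $nf$ and some signature $(P_v,Q_v)$. Put $p_v=\lfloor P_v/f\rfloor$ and $q_v=\lceil Q_v/f\rceil$. At any other archimedean place, hermitian modules are determined by their rank, and we put $p_v=n(V)$ and $q_v=\infty$. Define
$$p(V)=\min_{v|\infty}p_v,\qquad q(V)=\max_{v|\infty}q_v.$$
We call $V$ \emph{$j$-large} if $n(V)$, $p(V)$ and $q(V)$ satisfy (\ref{range}).

A \emph{unit vector} is a vector $e$ with $h(e,e)=1$. At a signed place it spans a positive definite subspace of dimension $f$. Hence, if $\tau$ is a set of $t\geq1$ unit vectors in $V$ with invertible Gram matrix, then $\tau^\perp$ is a hermitian module of rank $n(V)-t$, and
\begin{equation}\label{drop}
p(\tau^\perp)\geq p(V)-t,\qquad q(\tau^\perp)\geq q(V)-(t-1).
\end{equation}
A \emph{$t$-frame} is a $t$-tuple of pairwise orthogonal unit vectors. If $\tau$ is a $t$-frame, then $p(\tau^\perp)=p(V)-t$ and $q(\tau^\perp)=q(V)$.

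\subsection*{Approximating frames}
Write $\Af$ for the finite adeles of $k$. If $n(W)\geq3$ and $p(W),q(W)\geq1$, then $G(W)$ is semisimple and has no compact factor at some archimedean place. It therefore has \emph{strong approximation}: $G(W)(k)$ is dense in $G(W)(\Af)$ \cite[Thm.~7.12]{PR}.

\begin{lem}\label{frames}
Suppose that $n(W)\geq t+3$, $p(W)\geq t+1$ and $q(W)\geq1$. Let $Z$ be the variety of $t$-frames in $W$.
\begin{enumerate}
\item $Z(k)$ is nonempty, and $G(W)(k)$ acts transitively on it.
\item $G(W)(\Af)$ acts transitively on $Z(\Af)$, with open orbit maps.
\item $Z(k)$ is dense in $Z(\Af)$.
\end{enumerate}
\end{lem}
\begin{proof}
The variety $Z$ is homogeneous under $G(W)$. The stabilizer of a frame $\tau$ is $H=G(\tau^\perp)$, which is semisimple and simply connected. Such a homogeneous space has a rational point as soon as it has points at the archimedean places \cite[\S7]{Bo}. It has such points because $p(W)\geq t$.

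At a real place, $U(W)(k_v)$ is transitive on frames by Witt's theorem. It is the product of the image of $G(W)(k_v)$ and $U(\tau^\perp)(k_v)$, since determinants and real spinor norms can be corrected in $\tau^\perp$, which contains a unit vector. So $G(W)(k_v)$ is transitive. Now $H^1(k_v,H)$ is trivial at finite places, and $H^1(k,H)$ injects into the product of the real $H^1(k_v,H)$ \cite[Thms.~6.4, 6.6]{PR}. This gives transitivity at every finite place and over $k$.

Local orbits are open. At almost all places the integral points of $G(W)$ are transitive on those of $Z$, by Lang's theorem and Hensel's lemma. This proves (2), and (3) follows by strong approximation.
\end{proof}

\subsection*{The local groups}
If $n(W)\geq5$, then $G(W)$ is absolutely almost simple and isotropic at every finite place $v$. We will use two standard consequences.
\begin{itemize}
\item The group $G(W)(k_v)$ is noncompact and perfect, and its proper normal subgroups are central \cite[\S7.2]{PR}.
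\item Every proper open subgroup of $G(W)(k_v)$ is compact \cite{Pr}.
\end{itemize}

\section{A complex of congruent frames}\label{complex}
In this section and the next, we fix $d\geq1$, put $m=2d+1$, and assume that
\begin{equation}\label{hyp}
q(V)\geq d+1,\qquad p(V)\geq 2d+2,\qquad n(V)\geq\max(3d+2,\,2d+4).
\end{equation}
Fix an $m$-frame $e_1,\dots,e_m$ in $V$. Choose a $*$-stable order $\O\subset D$ and an $\O$-lattice $L\subset V$ which contains the $e_i$ and satisfies $h(L,L)\subset\O$. Choose an integer $N_0$ divisible by $4$ such that, at every prime $\fl\nmid N_0$ of $k$, the order $\O_\fl$ is a separable algebra and $L_\fl$ is unimodular. Below, $N$ is a multiple of $N_0$.

A \emph{vertex of color $i$} is a unit vector in $e_i+NL$. A \emph{selection} is a set of vertices of distinct colors. The Gram matrix of a selection is congruent to $1$ modulo $N$, so it is invertible. Let $Y_N$ be the simplicial complex whose simplices are the selections of pairwise orthogonal vertices.

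\begin{prp}\label{acyclic}
The reduced integral homology of $Y_N$ vanishes in degrees $\leq d-1$.
\end{prp}

\subsection*{Finding a new vertex}
Let $\beta$ be the reduced trace of $h$ down to $k$. It is a symmetric bilinear form. For a selection $\sigma$, let $\rho(\sigma)$ be the minimum over $\fl\nmid N$ of the rank modulo $\fl$ of $\beta$ on the lattice $L_\fl\cap\sigma^\perp$. Thus $\rho(\emptyset)=\delta\, n(V)$.

A unit vector of this lattice spans a unimodular summand, so passing to its orthogonal complement lowers the rank by $\delta$. Orthogonality to an arbitrary vector imposes at most $\delta$ linear conditions, so it lowers the rank by at most $2\delta$. Hence, if $\sigma\cup\tau$ is a selection with $\tau\subset\sigma^\perp$ and $|\tau|=t\geq2$, then
\begin{equation}\label{rho}
\rho(\sigma\cup\tau)\geq\rho(\sigma)-\delta(2t-1)\geq\rho(\sigma)-3\delta(t-1).
\end{equation}

\begin{lem}\label{vertex}
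Let $\sigma$ be a selection which omits the color $i$. If $q(\sigma^\perp)\geq1$ and $\rho(\sigma)\geq2\delta$, then some vertex of color $i$ is orthogonal to $\sigma$.
\end{lem}
\begin{proof}
Since $|\sigma|\leq2d$, the module $\sigma^\perp$ has $n\geq4$ and $p\geq2$. By Lemma \ref{frames}(3), it is enough to find a unit vector orthogonal to $\sigma$ in each completion of $e_i+NL$.

Let $\ell$ be a prime dividing $N$. The Gram matrix of $\sigma$ is invertible over $\O_\ell$, and $h(x,e_i)\in N\O$ for all $x\in\sigma$. So the projection $w$ of $e_i$ to $\sigma^\perp$ lies in $e_i+NL_\ell$, and $h(w,w)\in1+N^2\O_\ell$. As $4$ divides $N$, the binomial series gives a symmetric element $a=h(w,w)^{-1/2}$ in $1+N\O_\ell$. The vector $wa$ is as required.

Now let $\fl\nmid N$. Reduce $L_\fl\cap\sigma^\perp$ modulo $\fl$ and divide by the radical. The result is a module over $\O/\fl\O$ with a nondegenerate hermitian form, of dimension at least $2\delta$ over the residue field. By Morita equivalence it corresponds to a symmetric, alternating or hermitian space over a finite field of odd characteristic, or to a pair of dual spaces. Such a space contains every nondegenerate space of the same kind and of at most half its dimension. So the module contains a unit vector. Lift it to $w\in L_\fl\cap\sigma^\perp$ and multiply by $h(w,w)^{-1/2}$.
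\end{proof}

\subsection*{Proof of Proposition \ref{acyclic}}
For a selection $\sigma$, let $Y(\sigma)\subset Y_N$ be the full subcomplex on the vertices which are orthogonal to $\sigma$ and whose colors are omitted by $\sigma$. We prove the following by induction on $c\geq0$. The proposition is the case $\sigma=\emptyset$ and $c=d$.
\begin{itemize}
\item[($\star$)] If $\sigma$ omits at least $2c+1$ colors, $q(\sigma^\perp)\geq c+1$ and $\rho(\sigma)\geq\delta(3c+2)$, then the reduced homology of $Y(\sigma)$ vanishes in degrees $\leq c-1$.
\end{itemize}
Let $J$ be the complex of all selections of vertices of $Y(\sigma)$, orthogonal or not. By Lemma \ref{vertex} it is a join of at least $2c+1$ nonempty sets, so its reduced homology vanishes in degrees $\leq c-1$. It remains to show that $H_i(J,Y(\sigma))=0$ for $i\leq c$.

The \emph{bad part} of a simplex of $J$ is the set of its vertices that fail to be orthogonal to some other vertex of the simplex. The bad part is empty exactly for the simplices of $Y(\sigma)$, and otherwise it has at least two elements. The simplices with a given nonempty bad part $\tau$ are the unions of $\tau$ with a possibly empty simplex of $Y(\sigma\cup\tau)$. Filter the chain complex of the pair $(J,Y(\sigma))$ by the size of the bad part. The graded pieces are sums of augmented chain complexes of the $Y(\sigma\cup\tau)$, shifted up by $t=|\tau|\geq2$.

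If $t\geq c+2$, such a piece is zero in degrees $\leq c$. Otherwise put $c'=c-t+1$, so that $0\leq c'<c$. The selection $\sigma\cup\tau$ omits at least $2c+1-t\geq2c'+1$ colors. By (\ref{drop}) and (\ref{rho}) it satisfies the other two hypotheses of ($\star$) for $c'$. So the shifted complex has no homology in degrees $\leq c'-1+t=c$. \qed

\section{Passing to the limit of congruence covers}
Fix the coefficient group $A$, and write $\cH^b(W)=\widetilde H^b(G(W);A)$. The group $U(W)(k)$ acts on $G(W)$ by conjugation, and hence on $\cH^b(W)$. This action is compatible with restriction to submodules. For $I\subset\{1,\dots,m\}$, let $e_I$ be the frame $(e_i)_{i\in I}$ and let $V_I=e_I^\perp$.

Put $G=G(V)$. Let $\Gamma_N$ be the subgroup of $\Gamma(N)$ which preserves $L$ and acts trivially on $L/NL$. These groups are cofinal among congruence subgroups. The group $\Gamma_N$ acts on $Y_N$ preserving colors. Let $Y_{N,I}$ be the set of simplices whose set of colors is $I$.

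\begin{lem}\label{orbit}
For every $N$ there is a multiple $N'$ of $N$ with $Y_{N',I}\subset\Gamma_N\,e_I$ for all $I$.
\end{lem}
\begin{proof}
By (\ref{hyp}), Lemma \ref{frames} applies to frames of length at most $m$. Let $K$ be the closure of $\Gamma_N$ in $G(\Af)$. The orbit $Ke_I$ is open among adelic frames, so it contains $Y_{N',I}$ for a suitable $N'$. A simplex $\tau\in Y_{N',I}$ can then be written as $\tau=\kappa e_I=ge_I$, with $\kappa\in K$ and $g\in G(k)$. The element $g^{-1}\kappa$ lies in $G(V_I)(\Af)$. By strong approximation for $G(V_I)$, it equals $g'\kappa'$ with $g'\in G(V_I)(k)$ and $\kappa'\in K$. Then $gg'$ lies in $G(k)\cap K=\Gamma_N$ and takes $e_I$ to $\tau$.
\end{proof}

\begin{prp}\label{ss}
There is a first quadrant spectral sequence
$$E_1^{s,b}=\bigoplus_{|I|=s+1}\cH^b(V_I)\ \Longrightarrow\ \mathcal E^{s+b},$$
in which $d_1$ is the alternating sum of restriction maps. The restriction map $\cH^b(V)\to E_1^{0,b}$ factors through a map $\cH^b(V)\to\mathcal E^b$, which is bijective for $b<d$ and injective for $b=d$.
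\end{prp}
\begin{proof}
Let $\mathcal E^*$ be the direct limit over $N$ of the equivariant cohomology $H^*_{\Gamma_N}(Y_N;A)$. The claims about $\cH^b(V)\to\mathcal E^b$ follow from Proposition \ref{acyclic}. Take the direct limit of the spectral sequences of the skeleton filtrations. At level $N$, the summand of $E_1^{s,b}$ indexed by $I$ is the product, over the $\Gamma_N$-orbits in $Y_{N,I}$, of the cohomology groups of the stabilizers. Project to the orbit of $e_I$. In the limit this gives a surjection onto $\cH^b(V_I)$.

Suppose that a class is in the kernel. Then at some level $N$ its component on the orbit $\Gamma_Ne_I$ is zero. By Lemma \ref{orbit}, the whole class is zero at level $N'$.
\end{proof}

\section{The reflection lemma}
For a unit vector $e$, let $r_e\in U(V)(k)$ be the reflection $x\mapsto x-2e\,h(e,x)$. It acts trivially on the subgroup $G(e^\perp)$. Reflections in orthogonal vectors commute.

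\begin{lem}\label{reflection}
Suppose that $n(V)\geq m+4$, $p(V)\geq m+1$ and $q(V)\geq1$, and put $G=G(V)$. Let $B$ be a $U(V)(k)$-module in which every element is fixed by a congruence subgroup of $G(k)$. If
$$(r_{e_1}-1)\cdots(r_{e_m}-1)B=0$$
for every $m$-frame, then $G(k)$ acts trivially on $B$.
\end{lem}
\begin{proof}
By strong approximation, the action of $G(k)$ extends to an action of $G(\Af)$ with open stabilizers. Let $B_0$ be the submodule of $G(k)$-invariants, and let $\bar B=B/B_0$. If $x\in B$ is invariant modulo $B_0$, then $g\mapsto gx-x$ is a homomorphism $G(\Af)\to B_0$ with open kernel. It vanishes because the local groups are perfect. So $\bar B$ has no nonzero invariants.

We show by downward induction on $t$ that $(r_{e_1}-1)\cdots(r_{e_t}-1)\bar B=0$ for every $t$-frame. The case $t=m$ is the hypothesis, and the case $t=0$ is the lemma. Assume the statement for some $t\geq1$. Take a $(t-1)$-frame with orthogonal complement $W$, and take
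$$y\in(r_{e_1}-1)\cdots(r_{e_{t-1}}-1)\bar B.$$
Then $y$ is fixed by $r_e$ for every unit vector $e\in W$. Note that $n(W)\geq5$, and that $W$ contains unit vectors by Lemma \ref{frames}.

For $g\in G(W)(k)$, the commutator $g\cdot r_e(g)^{-1}\in G(W)(k)$ acts as $r_{ge}r_e$, so it fixes $y$. These commutators generate a normal subgroup of $G(W)(k)$. This subgroup is not central, because $G(W)(k)$ is Zariski dense and $r_e$ is a nontrivial automorphism of the connected group $G(W)$. Its closure in $G(W)(\Af)$ fixes $y$, and is normal by strong approximation. Taking commutators with $G(W)(k_v)$, we see that the closure contains $G(W)(k_v)$ for every finite place $v$.

So the stabilizer of $y$ in $G(k_v)$ is open and noncompact, and hence is all of $G(k_v)$. These groups and any open subgroup together generate $G(\Af)$. Thus $y$ is invariant, and $y=0$.
\end{proof}

\section{Proof of Theorem \ref{main}}
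We prove the following three statements together, for all hermitian modules $V$ and unit vectors $e\in V$, by induction on $j$.
\begin{itemize}
\item[$(T_j)$] If $V$ is $j$-large, then $G(V)(k)$ acts trivially on $\cH^j(V)$.
\item[$(I_j)$] If $V$ is $j$-large, then $\cH^j(V)\to\cH^j(e^\perp)$ is injective.
\item[$(S_j)$] If $e^\perp$ is $j$-large and $q(V)\geq j+2$, then $\cH^j(V)\to\cH^j(e^\perp)$ is surjective.
\end{itemize}
They are clear for $j=0$. Let $j\geq1$, and assume them in all smaller degrees.

\subsection*{Step 1: the lower rows}
Consider the spectral sequence of Proposition \ref{ss}, and let $b<j$ and $s\geq1$. We claim the following.
\begin{itemize}
\item[($\dagger$)] If $q(V)\geq b+2$ and $V_I$ is $b$-large whenever $|I|\leq s+1$, then $E_2^{s,b}=0$.
\end{itemize}
Remove the vectors of $e_I$ one at a time. By $(I_b)$ and $(S_b)$, the restriction $\cH^b(V)\to\cH^b(V_I)$ is bijective for $|I|\leq s+1$ and injective for $|I|=s+2$. So a cocycle in $E_1^{s,b}$ comes from an $s$-cocycle on a simplex with constant coefficients $\cH^b(V)$. Such a cocycle is a coboundary.

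\subsection*{Step 2: trivial action}
Let $V$ be $j$-large. Then (\ref{hyp}) holds with $d=j$. Take any $m$-frame, where $m=2j+1$. For $b<j$ and $|I|\leq j-b+1$ we have
\begin{equation}\label{count}
p(V_I)\geq j+b+2\geq2b+3,\qquad n(V_I)\geq2j+b+3\geq3b+4 .
\end{equation}
Also $q(V_I)=q(V)\geq b+2$. So ($\dagger$) gives $E_2^{j-b,b}=0$ for all $b<j$. By Proposition \ref{ss}, the restriction map
\begin{equation}\label{joint}
\cH^j(V)\longrightarrow\bigoplus_{i=1}^m\cH^j(e_i^\perp)
\end{equation}
is injective.

The reflection $r_{e_i}$ acts trivially on $\cH^j(e_i^\perp)$, so the image of $r_{e_i}-1$ restricts to zero there. The reflections commute, so the image of $\prod_i(r_{e_i}-1)$ lies in the kernel of (\ref{joint}), and the product is zero. Every class in $\cH^j(V)$ is fixed by a congruence subgroup on which it is defined. Since $n(V)\geq3j+4\geq m+4$, Lemma \ref{reflection} applies and gives $(T_j)$.

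\subsection*{Step 3: injectivity}
Keep $V$ as in Step 2. The group $G(V)(k)$ is transitive on unit vectors and acts trivially on $\cH^j(V)$. So the kernel of $\cH^j(V)\to\cH^j(e^\perp)$ does not depend on $e$. It is zero because (\ref{joint}) is injective. This proves $(I_j)$.

We record a consequence. Suppose that $W$ is $j$-large and $w\in W$ satisfies $h(w,w)=2$. Apply $(I_j)$ to the form $h/2$, which has the same groups and indices. We find that $\cH^j(W)$ injects into $\cH^j(w^\perp)$. Hence the reflection in $w$ acts trivially on $\cH^j(W)$.

\subsection*{Step 4: surjectivity}
Let $V$ and $e$ be as in $(S_j)$. Then $p(V)\geq2j+4$ and $n(V)\geq3j+5$, so (\ref{hyp}) holds with $d=j+1$. By Lemma \ref{frames} we can complete $e_1=e$ to an $m$-frame, where now $m=2j+3$. The inequalities (\ref{count}) hold for $b<j$ and $|I|\leq j-b+2$. So ($\dagger$) gives $E_2^{j-b+1,b}=0$ for all $b<j$. These groups are the targets of the higher differentials leaving $E_2^{0,j}$. Since $\cH^j(V)=\mathcal E^j$, the map $\cH^j(V)\to E_2^{0,j}$ is onto.

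It remains to extend a given $x\in\cH^j(V_{\{1\}})$ to an element of $E_2^{0,j}$. The symmetric group on the colors acts on $V$ by permuting the $e_i$ and fixing their orthogonal complement. The transposition $(a\,a')$ is the reflection in $e_a-e_{a'}$. By the end of Step 3, the stabilizer of the color $1$ fixes $x$. So we can define $x_a\in\cH^j(V_{\{a\}})$ to be $\pi x$, for any permutation $\pi$ with $\pi(1)=a$. The transposition $(a\,a')$ takes $x_a$ to $x_{a'}$ and acts trivially on $V_{\{a,a'\}}$. Hence $x_a$ and $x_{a'}$ have the same restriction to $V_{\{a,a'\}}$. Thus $(x_a)\in E_2^{0,j}$, which proves $(S_j)$ and completes the induction. \qed

\section{Proof of Theorem \ref{growth}}
We may assume that $j\geq1$. All smaller degrees are in the stable range as well. For a prime $\lambda$, let $K_\lambda$ be the closure of $\Gamma$ in $G(k\otimes\Q_\lambda)$. Let $S$ be the set of primes dividing $N$, and put $K_S=\prod_{\lambda\in S}K_\lambda$ and $K^S=\prod_{\lambda\notin S}K_\lambda$. We write $K_S(N)$, and so on, for principal congruence subgroups. Cohomology of profinite groups is continuous cohomology. The homology groups of $\Gamma(N)$ are finitely generated \cite{BS}.

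\subsection*{Completing only at $S$}
Let $\cH_S^b(A)=\varinjlim_tH^b(\Gamma(N^t);A)$. The group $\Lambda=G(k)\cap\GL_R\Z[1/N]$, which contains $\Gamma$, acts on it.

\begin{lem}\label{partial}
For $b\leq j$, the group $\Lambda$ acts trivially on $\cH^b_S(A)$.
\end{lem}
\begin{proof}
Take the limit of the Hochschild--Serre spectral sequences for the normal subgroups $\Gamma(N^tN')\subset\Gamma(N^t)$, with $N'$ prime to $N$. By strong approximation, the limit is a $\Lambda$-equivariant spectral sequence
$$H^a(K^S;\widetilde H^b(G;A))\Longrightarrow\cH_S^{a+b}(A).$$
The group $\Lambda$ acts on $K^S$ by inner automorphisms, and by Theorem \ref{main} it acts trivially on the coefficients when $b\leq j$. So it acts trivially on the graded pieces of a finite filtration of $\cH^b_S(A)$. The action extends, with open stabilizers, to the perfect group $\prod_{\lambda\in S}G(k\otimes\Q_\lambda)$, in which $\Lambda$ is dense. A perfect group which acts trivially on the graded pieces of a finite filtration acts trivially.
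\end{proof}

In the same way, for $N'=1$ and for $N'=N$, there is a $\Gamma$-equivariant spectral sequence
\begin{equation}\label{hs}
H^a(K_S(N');\cH^b_S(A))\Longrightarrow H^{a+b}(\Gamma(N');A).
\end{equation}
If $A$ is a $\Z[1/N]$-module, then $K_S(N)$ has no higher cohomology with these coefficients, so $H^j(\Gamma(N);A)=\cH^j_S(A)$. Taking $A=\Q/\Z[1/N]$ and dualizing gives part (1).

\subsection*{The homology of the compact groups}
\begin{lem}\label{local}
There is a positive integer $c$ such that the following hold for all primes $\lambda$ and $\ell$ and all $a\leq j+1$.
\begin{enumerate}
\item $\dim H^a(K_\lambda(\lambda^t);\F_\ell)\leq c$ for $t\geq0$.
\item For $t\geq1$, the torsion of $H_a(K_\lambda(\lambda^t);\Z_\lambda)$ is killed by $c\lambda^t$, and $K_\lambda$ acts trivially on the quotient by the torsion.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\fg$ be the Lie ring of integer matrices in the Lie algebra of $\mathrm{Res}_{k/\Q}G$. Suppose that $t\geq1$ and $\lambda^t\neq2$. Then $K_\lambda(\lambda^t)$ is the uniform pro-$\lambda$ group with Lie ring $\lambda^t\fg\otimes\Z_\lambda$. Its cohomology with coefficients in $\F_\lambda$ is an exterior algebra on $\dim\fg$ generators \cite{La}. Its homology with coefficients in $\Z_\lambda$ is that of its Lie ring \cite{HKN}. The standard complex of $\lambda^t\fg$ is that of $\fg$ with the differential multiplied by $\lambda^t$, which gives the bound on the torsion. The action of $K_\lambda$ on the homology with coefficients in $\Q_\lambda$ is the adjoint action on Lie algebra homology \cite{La}. It is trivial because $G$ is connected. The groups $K_2$ and $K_2(2)$ contain $K_2(4)$ with finite index and only affect the constant.

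It remains to treat (1) for $t=0$ and odd $\lambda$. The quotient $K_\lambda/K_\lambda(\lambda)$ is a subgroup of $\GL_R\F_\lambda$. A Sylow $\ell$-subgroup of it has order at most $\lambda^{R^2}$ if $\ell=\lambda$, and is monomial over $\overline\F_\lambda$ otherwise. In both cases it has a subnormal series with cyclic quotients, whose length is bounded in terms of $R$. For a cyclic group and a finite $\F_\ell$-module, the dimension of each cohomology group is at most that of the module. The bound now follows from the Hochschild--Serre spectral sequence.
\end{proof}

\subsection*{Betti numbers}
Take $A=\F_\ell$. By Lemma \ref{local}(1) and the K\"unneth formula, the groups $H^a(K_S;\F_\ell)$ and $H^a(K_S(N);\F_\ell)$ with $a\leq j+1$ have dimension at most some $D_0=O(\omega(N)^{j+1})$, uniformly in $\ell$. Put $\beta_b=\dim\cH_S^b(\F_\ell)$. By Lemma \ref{partial} and (\ref{hs}) with $N'=1$,
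$$\beta_b\leq\dim H^b(\Gamma;\F_\ell)+D_0(\beta_0+\dots+\beta_{b-1})\qquad(b\leq j).$$
So $\beta_0,\dots,\beta_j$ are bounded by a fixed polynomial in $\omega(N)$. By (\ref{hs}) with $N'=N$, the same is true of $\dim H^j(\Gamma(N);\F_\ell)$. The bound for other fields follows by universal coefficients. This proves part (2).

\subsection*{Torsion}
Let $\Phi=\Gamma/\Gamma(N)$, so that $|\Phi|\leq N^{R^2}$. Call a $\Phi$-module $B$ \emph{$u$-trivial} if $u(g-1)B=0$ for all $g\in\Phi$. This property passes to subquotients. An extension of a $u$-trivial module by a $u'$-trivial one is $uu'|\Phi|$-trivial. Indeed, for each element $x$ the map $g\mapsto uu'(g-1)x$ takes invariant values, so it is a homomorphism and is killed by $|\Phi|$.

Use (\ref{hs}) with $N'=N$ and $A=\Q_\ell/\Z_\ell$. For $b\leq j$, the coefficient module $B=\cH^b_S(A)$ is an $\ell$-primary group with trivial action. If $\ell\nmid N$, only the column $a=0$ is nonzero. If $\ell\mid N$, write $H_a=H_a(K_\ell(N);\Z_\ell)$. Then the term in position $(a,b)$ is an extension of $\Hom(H_a,B)$ by $\Ext(H_{a-1},B)$. Both are $cN$-trivial by Lemma \ref{local}(2). It follows that $H^j(\Gamma(N);\Q_\ell/\Z_\ell)$ is $u$-trivial for
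$$u=(cN|\Phi|)^{2j+2}.$$
This integer does not depend on $\ell$, so by duality $H_j(\Gamma(N);\Z)$ is $u$-trivial.

The composition of $H_j(\Gamma(N);\Z)\to H_j(\Gamma;\Z)$ with the transfer is $\sum_{g\in\Phi}g$. Hence the kernel of this map is killed by $u|\Phi|$, and the exponent of $H_j(\Gamma(N);\Z)_{\rm tors}$ is at most a fixed power of $N$. The number of generators of this group is bounded by part (2). This proves part (3). \qed

\section{Questions}
The results above leave several problems open.
\begin{itemize}
\item(The full range)
Does Theorem \ref{main} hold in all degrees below the rank, for every arithmetic lattice in a simple Lie group? For the unitary lattices in $\SL_n\R$ we reach only about a third of the rank.
\item(Division algebras)
For units of a division algebra of prime degree, which are among the lattices singled out in \cite{AN}, there are no frames and no large centralizers. Is there a substitute for the complex $Y_N$ in degrees $j\geq2$?
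\item(The first unstable degree)
For $\SO(p,q)$ with $p>2q$, the argument stops in degree $q$ because the orthogonal complement of a selection can be definite. Is there new torsion in this degree, beyond the stable classes, and is it carried by flats?
\item(The stable groups)
Can the groups $\widetilde H^j(G;A)$ in the stable range be computed in terms of the hermitian $K$-theory of $k$ and of its completions?
\end{itemize}

\end{document}
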